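\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\pd}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Tm}{T_{\max}}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\begin{center}
\Large{\textbf{Escape to infinity in finite time
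for nonlinear Schr\"odinger equations of derivative type}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For the derivative nonlinear Schr\"odinger equation with a focusing quintic term of any size,
we prove that an unstable solitary wave and a stable one can form a self-accelerating pair.
This gives $H^1$ solutions whose whole mass concentrates and escapes to spatial infinity in finite time.
The concentrated mass takes a continuum of values.
We also obtain global solutions of negative energy whose $H^1$ norm grows exponentially.
\end{abstract}

\section{Introduction}

We are concerned with the formation of singularities for the equation
\begin{equation}\label{dnls}
i\pd_tu=-\pd_x^2u-i|u|^2\pd_xu-b|u|^4u,\quad (t,x)\in\R\times\R,
\end{equation}
with a constant $b>0$.
For $b=0$ the equation is integrable, and Bahouri and Perelman \cite{BP} proved that all its $H^1$ solutions are global.
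For $\theta=(\theta_0,\theta_1)\in\R^2$ and $\lambda>0$, put
$$T(\theta)v(x)=e^{i\theta_0}v(x-\theta_1),\quad S_\lambda v(x)=\lambda^{1/2}v(\lambda x).$$
Eq.~\eqref{dnls} is invariant under $T(\theta)$ and under $u(t)\mapsto S_\lambda u(\lambda^2t)$, so it is mass critical.
We write $(v_1,v_2)=\Re\int v_1\overline{v_2}\,dx$ and $\|v\|=\|v\|_{L^2}$, and set
\begin{gather*}
E(v)=\frac12\|\pd_xv\|^2-\frac14(i|v|^2\pd_xv,v)-\frac b6\|v\|_{L^6}^6,\\
Q_0(v)=\frac12\|v\|^2,\quad Q_1(v)=\frac12(i\pd_xv,v).
\end{gather*}
Then \eqref{dnls} reads $\pd_tu=X(u)$, where
$$X(u)=-iE'(u)=i\pd_x^2u+f(u),\quad f(u)=-|u|^2\pd_xu+ib|u|^4u.$$

We use the following facts from the local theory of Ozawa \cite{oza}.
Each $u_0\in H^1(\R)$ gives a unique maximal solution, which depends continuously on $u_0$,
conserves $E$, $Q_0$ and $Q_1$, and exists as long as its $H^1$ norm stays bounded.
On a compact interval $I$, its norm in $L^4(I,W^{1,\infty})$ is bounded in terms of $|I|$ and its norm in $L^\infty(I,H^1)$.

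Let $\gamma=1+\frac{16}3b$.
For $\omega=(\omega_0,\omega_1)$ with $\omega_1^2<4\omega_0$, put $\mu_\omega=\sqrt{\omega_0-\omega_1^2/4}$.
Eq.~\eqref{dnls} has the solitary wave $T(\omega t)\phi_\omega$, where
\begin{equation}\label{sol}
\begin{split}
&\phi_\omega(x)=\tilde\phi_\omega(x)\exp\Big(\frac i2\omega_1x-\frac i4\int_{-\infty}^x\tilde\phi_\omega(y)^2\,dy\Big),\\
&\tilde\phi_\omega(x)=\Big\{\frac{8\mu_\omega^2}{\sqrt{\omega_1^2+4\gamma\mu_\omega^2}\,\cosh(2\mu_\omega x)-\omega_1}\Big\}^{1/2}.
\end{split}
\end{equation}
Ohta \cite{ohta} proved that this wave is orbitally stable if $Q_1(\phi_\omega)>0$ and unstable if $Q_1(\phi_\omega)<0$.
The borderline waves, for which $Q_1(\phi_\omega)=0$, are also unstable
(Ning \cite{ning} for small $b$, and Fukaya and Hayashi \cite{FH} for all $b>0$).
They all have the same mass $M_*=\|\phi_\omega\|^2$, and Hayashi \cite{hay} proved that solutions of smaller mass are global and bounded.
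In Remark 4 of \cite{ohta}, Ohta asked whether \eqref{dnls} has blowup solutions, and how they are related to the unstable waves.

We show that the unstable waves near the borderline are themselves blowup profiles,
and that the blowup they produce differs sharply from that of the mass critical power nonlinearity.
Each of them has to be paired with a stable wave of the same speed and opposite momentum.

To describe the pairs, let $\omega_1>0$ and define $\tau\in(0,\pi/2)$ by $\tan\tau=2\sqrt\gamma\,\mu_\omega/\omega_1$.
Lemma 1 and Remark 2 of \cite{ohta} give
\begin{equation}\label{values}
Q_0(\phi_\omega)=\frac{2(\pi-\tau)}{\sqrt\gamma},\quad
Q_1(\phi_\omega)=\omega_1m(\tau),\quad
E(\phi_\omega)=-\frac{\omega_1}2Q_1(\phi_\omega),
\end{equation}
where $m(\tau)=\gamma^{-3/2}\{\tan\tau-(\gamma-1)(\pi-\tau)\}$.
We have $m'>0$ and $m''>0$, and $m$ has exactly one zero $\tau_*$.
For small $\delta>0$, put $\tau_-=\tau_*-\delta$ and define $\tau_+$ by $m(\tau_+)=-m(\tau_-)$.
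Let $\omega^*$ and $\hat\omega^\pm$ be the parameters with speed $\omega_1=1$ that correspond to $\tau_*$ and $\tau_\pm$.
Thus $\phi_{\hat\omega^+}$ is stable and $\phi_{\hat\omega^-}$ is unstable. We put
$$\mu=\mu_{\hat\omega^-},\quad c_\delta=\frac{2\mu}{m(\tau_+)},\quad
M(\delta)=\|\phi_{\hat\omega^+}\|^2+\|\phi_{\hat\omega^-}\|^2.$$
The notation $A\sim B$ means $A/B\to1$, and $A\asymp B$ means that $A/B$ lies between two positive constants.

\begin{definition}\label{def1}
A solution $u\in C([0,\Tm),H^1(\R))$ of \eqref{dnls} is called a {\em runaway pair} with parameter $\delta$ if
$$u(t)=T(\theta^+(t))S_{\lambda(t)}\phi_{\hat\omega^+}+T(\theta^-(t))S_{\lambda(t)}\phi_{\hat\omega^-}+r(t),$$
where, with $x_\pm=\theta_1^\pm$, we have as $t\to\Tm$
\begin{gather*}
\lambda\to\infty,\quad x_+\to\infty,\quad x_+-x_-\sim\frac{\log\lambda}{2\mu\lambda},\\
\|r(t)\|+\lambda^{-1}\|\pd_xr(t)\|\to0,\quad \|u(t)\|_{H^1(|x-x_+(t)|>1)}\to0.
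\end{gather*}
\end{definition}

A runaway pair has mass $M(\delta)$, and $\|\pd_xu(t)\|\asymp\lambda(t)$. Our results are as follows.

\begin{theorem}\label{thm1}
For every $b>0$ there is $\delta_0>0$ with the following property.
For any $\delta\in(0,\delta_0)$, $p_0<0$ and $E_0\in\R$,
there is a runaway pair $u$ with parameter $\delta$ such that $Q_1(u)=p_0$, $E(u)=E_0$, $\Tm<\infty$ and
$$\lambda(t)\sim\frac1{c_\delta|p_0|(\Tm-t)},\quad x_\pm(t)\sim\frac1{c_\delta|p_0|}\log\frac1{\Tm-t}.$$
\end{theorem}

\begin{theorem}\label{thm2}
For any $b>0$, $\delta\in(0,\delta_0)$ and $E_0<0$,
there is a runaway pair $u$ with parameter $\delta$ such that $Q_1(u)=0$, $E(u)=E_0$, $\Tm=\infty$ and
$$\lim_{t\to\infty}\frac1t\log\|\pd_xu(t)\|=c_\delta|E_0|.$$
\end{theorem}

\begin{theorem}\label{thm3}
For any $b>0$ and every sufficiently large $M$, there is an $H^1$ solution of \eqref{dnls} of mass $M$
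such that $\Tm<\infty$ and $\|u(t)\|_{H^1(-\infty,L)}\to0$ as $t\to\Tm$ for all $L\in\R$.
\end{theorem}

\begin{remark}
For the equation $i\pd_tu+\Delta u+|u|^{4/d}u=0$ on $\R^d$, Merle and Rapha\"el \cite{MR} conjectured that,
at a finite blowup time, $|u(t)|^2$ converges to an integrable function plus finitely many Dirac masses at points of $\R^d$.
A proof, which includes the tightness of the mass, is given in the recent preprint of Zhang \cite{zhang}.
The corresponding statement for \eqref{dnls} is false: the solutions in Theorem \ref{thm1} have no blowup point, and all of their mass is lost.
Escape in finite time is known for the critical generalized KdV equation \cite{MMR}, where the escaping bubble has the mass of the ground state.
\end{remark}

\begin{remark}
The blowup mass for \eqref{dnls} is not quantized.
For a runaway pair, $|u(t,\cdot+x_+(t))|^2$ converges to a Dirac mass of weight $M(\delta)$.
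By Lemma \ref{lem:pair} below, these weights cover an open interval with left endpoint $2M_*$.
\end{remark}

\begin{remark}
If $u$ is as in Theorem \ref{thm1}, then $\overline{u(\Tm-t,-x)}$ is a nonzero solution of \eqref{dnls}
in $C([0,\Tm],H^1_{\rm loc})\cap L^\infty((0,\Tm),L^2)$ with zero initial data.
Theorem \ref{thm2} has no analogue for the quintic equation without the derivative term,
where negative energy forces blowup in finite time \cite{OT}.
\end{remark}

\begin{remark}
We treat only the unstable waves close to the borderline.
We do not claim that runaway pairs are stable, nor that blowup occurs for data near a single unstable wave.
\end{remark}

The mechanism can be seen from \eqref{values}.
The physical momentum is $-2Q_1$, so the inertia of a wave is proportional to $-m(\tau)$.
It is positive for the unstable wave and negative for the stable one.
We shall prove that the two waves attract each other.
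If the stable one is in front, both of them therefore accelerate to the right.
Since their masses are almost conserved, they shrink as they speed up.

Runaway motion of two opposite masses goes back to Bondi \cite{bondi}.
It was studied formally and numerically for solitons of a coupled system by Sakaguchi and Malomed \cite{SM}.
Blowup driven by the interaction of copies of one ground state was constructed by Martel and Rapha\"el \cite{MaR} (see also \cite{LY}).
Our two waves have different frequencies, so their first order interaction oscillates and the force is of second order.
A force of this kind was used by Martel and Nguyen \cite{MN} for a system with two conserved masses.
As they point out, the usual energy method does not seem to suffice for a scalar equation.
We replace it by an $L^2$ estimate based on an almost invariant projection, in the spirit of adiabatic theory \cite{nen}.
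The last step follows the backward construction of Merle \cite{merle}, with the shooting argument of C\^ote, Martel and Merle \cite{CMM}.

As in \cite{ohta}, let $d''(\omega)=[\pd_{\omega_l}Q_k(\phi_\omega)]_{k,l=0,1}$ be the Hessian of
$d(\omega)=(E+\omega_0Q_0+\omega_1Q_1)(\phi_\omega)$. Put $\hat\Delta=\hat\omega_0^+-\hat\omega_0^-$.

\begin{lemma}\label{lem:pair}
{\rm (1)} $M(\delta)$ is continuous, $M(\delta)>2M_*$, and $M(\delta)\to2M_*$ as $\delta\to0$.

\noindent{\rm (2)} $\hat\Delta\asymp\mu_{\hat\omega^+}-\mu_{\hat\omega^-}\asymp\mp\det d''(\hat\omega^\pm)\asymp\delta$,
and $d''(\hat\omega^-)$ is negative definite.

\noindent{\rm (3)} $d''(\omega^*)$ is negative semidefinite, and its kernel is spanned by $(2\omega_0^*,1)$.
\end{lemma}

\begin{proof}
Strict convexity gives $m((\tau_++\tau_-)/2)<0$, that is, $\tau_++\tau_-<2\tau_*$. Also $\tau_+-\tau_*\sim\delta$.
By \eqref{values}, we have $\pd_{\omega_0}Q_0(\phi_\omega)<0$ and $\det d''(\omega)=m(\tau)\,\pd_{\omega_0}Q_0(\phi_\omega)$.
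By scaling, $d''(\omega)$ maps $(2\omega_0,\omega_1)$ to $(0,Q_1(\phi_\omega))$. All the assertions follow.
\end{proof}

Section \ref{sect2} deals with the linearization at one solitary wave, and determines the sign of the force.
In Section \ref{sect3} we construct approximate runaway pairs.
Section \ref{sect4} provides the quadratic form that controls the error, and the theorems are proved in Section \ref{sect5}.

\section{The linearized operator}\label{sect2}

We identify $\C$ with $\R^2$ and write $J$ for multiplication by $i$.
For spectral theory we complexify, using a new imaginary unit $\ii$ that commutes with $J$.
Conjugation with respect to $\ii$ is denoted by $v^*$.
We call $v$ {\em real} if $v=v^*$, that is, if it is an ordinary function from $\R$ to $\C$.
The forms $(v_1,v_2)$ and
$$\sigma(v_1,v_2)=(Jv_1,v_2)$$
are extended bilinearly. Put
\begin{gather*}
D_\omega=-\pd_x^2+\omega_0+\omega_1J\pd_x,\quad B_\omega=Jf'(\phi_\omega),\\
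L_\omega=D_\omega+B_\omega,\quad A_\omega=-JL_\omega.
\end{gather*}
The operator $B_\omega$ is symmetric and of first order, with coefficients $O(e^{-2\mu_\omega|x|})$.
Let $e_0=i\phi_\omega$ and $e_1=-\pd_x\phi_\omega$. Differentiating the equation for $\phi_\omega$, we get
\begin{equation}\label{jordan}
A_\omega e_k=0,\quad A_\omega\pd_{\omega_k}\phi_\omega=e_k,\quad
\sigma(e_k,e_l)=0,\quad\sigma(e_k,\pd_{\omega_l}\phi_\omega)=-d''(\omega)_{kl}.
\end{equation}
By Proposition 1.2 of \cite{FH}, $L_\omega$ has exactly one negative eigenvalue, which is simple,
its kernel is spanned by $e_0$ and $e_1$, and the rest of its spectrum is positive and bounded away from zero.

\subsection{Sign of the interaction}

\begin{lemma}\label{lem:schur}
{\rm (1)} There is $c>0$ such that, for $\omega$ near $\omega^*$,
the operator $z-A_\omega=J(L_\omega-zJ)$ is invertible whenever $0<|z|\le c\,|\det d''(\omega)|^{1/2}$.

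\noindent{\rm (2)} Let $F_\delta\to F$ in $L^2$ as $\delta\to0$.
Assume that $(F,e)\ne0$, where $e=2\omega_0^*e_0+e_1$ is taken at $\omega=\omega^*$. Then, for small $\delta$,
$$\big((L_{\hat\omega^+}-\ii\hat\Delta J)^{-1}F_\delta,F_\delta^*\big)\asymp\delta^{-3}.$$
\end{lemma}

\begin{proof}
Let $G(z)$ be the inverse of the compression of $L_\omega-zJ$ to $(\ker L_\omega)^\perp$, extended by zero on $\ker L_\omega$.
It is analytic and bounded for small $z$, uniformly for $\omega$ near $\omega^*$, and its transpose is $G(-z)$.
Write $v=\sum a_ke_k+h$ with $h\perp\ker L_\omega$.
By \eqref{jordan}, the equation $(L_\omega-zJ)v=F$ is equivalent to
$$h=G(z)\Big(F+z\sum_ka_kJe_k\Big),\quad
z^2\sum_k\Xi_{lk}(z)a_k=(F,e_l)-z(G(z)F,Je_l),$$
where $\Xi_{lk}(z)=(G(z)Je_k,Je_l)$.
Since $Je_k=L_\omega\pd_{\omega_k}\phi_\omega$, we have $\Xi(0)=-d''(\omega)$.
The transpose of $\Xi(z)$ is $\Xi(-z)$, so $\det\Xi(z)=\det d''(\omega)+O(z^2)$. This proves (1).

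Now let $\omega=\hat\omega^+$ and $z=\ii\hat\Delta$.
By Lemma \ref{lem:pair} (3), the adjugate of $\Xi(z)$ converges as $\delta\to0$ to $c_1\mathsf k\otimes\mathsf k$,
where $c_1>0$ and $\mathsf k=(2\omega_0^*,1)$. Hence the solution $v$ with right-hand side $F_\delta$ satisfies
$$(v,F_\delta^*)=\frac{c_1|(F,e)|^2+o(1)}{-\hat\Delta^2\det d''(\hat\omega^+)}.$$
This number is real, since $L_\omega-\ii\hat\Delta J$ is Hermitian. Thus (2) follows from Lemma \ref{lem:pair} (2).
\end{proof}

Consider real functions $\psi(\vt,x)$ of the form $\psi^c(x)\cos\vt+\psi^s(x)\sin\vt$, and let $\Av$ be the mean in $\vt$.
For $(\omega,\Delta)$ near $(\hat\omega^+,\hat\Delta)$, the operator $\cL=L_\omega-\Delta J\pd_\vt$ is symmetric and,
by Lemma \ref{lem:schur}, invertible on square integrable functions of this form. We define
\begin{equation}\label{defB}
\cB(\psi_1,\psi_2)=\Av\big\{(B_\omega\psi_1,\psi_2)-(\cL^{-1}B_\omega\psi_1,B_\omega\psi_2)\big\}.
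\end{equation}
This form is symmetric and invariant under translations of $\vt$.
Since $\mu_{\hat\omega^+}>\mu$, it also makes sense for
$$\psi_0(\vt,x)=e^{-i\vt}e^{(i/2-\mu)x},$$
which is the right tail of the unstable wave as seen from the stable one.

\begin{lemma}\label{lem:sign}
Let $(\omega,\Delta)=(\hat\omega^+,\hat\Delta)$. Then $\cB(\psi_0,\psi_0)<0$ for small $\delta$.
\end{lemma}

\begin{proof}
The first term in \eqref{defB} is $O((\mu_{\hat\omega^+}-\mu)^{-1})=O(\delta^{-1})$.
Write $B_\omega\psi_0=F_\delta e^{\ii\vt}+F_\delta^*e^{-\ii\vt}$.
Then $F_\delta$ converges in $L^2$, and the second term is $-2((L_\omega-\ii\hat\Delta J)^{-1}F_\delta,F_\delta^*)$.
By Lemma \ref{lem:schur} (2), it suffices to show that $(B_\omega\psi_0,e)$ is not identically zero in $\vt$
in the limit $\omega=\omega^*$, $\mu=\mu_{\omega^*}$.

Write $e=e^{ix/2}\varphi$. Then $B_\omega e=-D_\omega e=e^{ix/2}(\varphi''-\mu^2\varphi)$, and so
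$$(B_\omega\psi_0,e)=\Re\Big\{e^{i\vt}\int(\varphi''-\mu^2\varphi)e^{-\mu x}\,dx\Big\}
=-2\mu\,\Re\Big\{e^{i\vt}\lim_{x\to-\infty}e^{-\mu x}\varphi(x)\Big\}.$$
By \eqref{sol}, the limit is a positive multiple of $2i\omega_0^*-i/2-\mu\ne0$.
\end{proof}

\subsection{The positive frequency projection}

We now fix the constants.
Proposition \ref{prop2} below involves an absolute constant $C_0$, which we take to be a positive integer. We put
\begin{equation}\label{const}
n=8C_0+9,\quad K=3(C_0+2n).
\end{equation}
The iterations in Sections \ref{sect3} and \ref{sect4} have a number of steps determined by $K$.
They produce trigonometric polynomials whose degrees are bounded by a number $n_0$ that depends only on $K$.
Put
$$a=\tfrac9{10}\mu,\quad\rho=\delta^{3/4}.$$
We fix $\delta$ so small that Lemma \ref{lem:sign} holds and
\begin{equation}\label{small}
\begin{gathered}
0<n_0(\omega_0^+-\omega_0^-)<\rho,\quad 4\rho<c\,|\det d''(\omega^\pm)|^{1/2},\\
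8\rho<\mu_{\omega^\pm}^2-a^2,\quad\mu_{\omega^-}<\mu_{\omega^+}<2\mu_{\omega^-}
\end{gathered}
\end{equation}
for $\omega^\pm=\hat\omega^\pm$. This is possible by Lemma \ref{lem:pair}, and it determines $\delta_0$.
Then \eqref{small} holds for $\omega^\pm$ in small closed discs $\Omega_\pm$ centered at $\hat\omega^\pm$.
From now on, constants $C$ may depend on $\delta$ and $K$.
Let $H^s_\alpha$ be the space with norm $\|e^{\alpha\langle x\rangle}v\|_{H^s}$, where $\langle x\rangle=(1+|x|^2)^{1/2}$.

Let $\omega\in\Omega_\pm$, and let $\cX_0$ be the span of $e_k$ and $\pd_{\omega_k}\phi_\omega$ $(k=0,1)$.
By \eqref{jordan}, $\sigma$ is nondegenerate on $\cX_0$.
Theorem 5.1 of \cite{gss2} says that $A_\omega$ has a pair of nonzero real eigenvalues if $d''(\omega)$ is nonsingular and
the number of negative eigenvalues of $L_\omega$ minus the number of positive eigenvalues of $d''(\omega)$ is odd.
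Thus, for $\omega\in\Omega_-$, there are $\nu>0$ and real eigenfunctions with
$$A_\omega Y_1=\nu Y_1,\quad A_\omega Y_2=-\nu Y_2.$$
They are $\sigma$-orthogonal to $\cX_0$. Moreover $\sigma(Y_1,Y_2)\ne0$.
Otherwise the form $(L_\omega v_1,v_2)=\sigma(A_\omega v_1,v_2)$ would vanish on the span of $e_0,e_1,Y_1,Y_2$,
whereas $L_\omega$ has only three nonpositive eigenvalues.
Put $\cX_d=\cX_0$ for $\omega\in\Omega_+$, and $\cX_d=\cX_0\oplus\operatorname{span}\{Y_1,Y_2\}$ for $\omega\in\Omega_-$.
Let $\cX_c$ be the $\sigma$-orthogonal complement of $\cX_d$. The splitting $L^2=\cX_d\oplus\cX_c$ is invariant under $A_\omega$.

\begin{lemma}\label{lem:res}
Let $\omega\in\Omega_\pm$.

\noindent{\rm (1)} $(L_\omega v_1,v_2^*)$ is an equivalent inner product on $\cX_c\cap H^1$, and $A_\omega$ is skew-adjoint for it.

\noindent{\rm (2)} The restriction of $A_\omega$ to $\cX_c$ has no spectrum in the strip $|\Im z|\le4\rho$.

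\noindent{\rm (3)} Let $s\in\R$, $|\alpha|\le a$ and $0\le r\le2$.
For $z$ in this strip and outside a fixed neighborhood of $0$ (and of $\pm\nu$ if $\omega\in\Omega_-$),
the resolvent $\cR(z)=(z-A_\omega)^{-1}$ satisfies
\begin{equation}\label{res}
\|\cR(z)\|_{H^s_\alpha\to H^{s+r}_\alpha}\le C\langle z\rangle^{r/2-1},
\end{equation}
and so do its derivatives in $\omega$. Also $\cX_d\subset H^s_a$.
\end{lemma}

\begin{proof}
Let $\cR_0(z)=(z+JD_\omega)^{-1}$.
On each eigenspace of $J$, the conjugate of $-JD_\omega$ by $e^{\alpha x}$ is a Fourier multiplier.
After a real shift of the frequency $k$, its symbol is $\pm\ii\{(k+\ii\alpha)^2+\mu_\omega^2\}$.
By \eqref{small}, its distance from a point $z$ of the strip is at least a constant times $1+k^2+|z|$.
Since $H^s_\alpha$ is the intersection or the sum of the two spaces $e^{\pm\alpha x}H^s$, the bound \eqref{res} holds for $\cR_0$ in the whole strip.
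The operator $V=f'(\phi_\omega)$ maps $H^{s+1}_{-a}$ to $H^s_a$.
Hence, in the strip, $z-A_\omega:H^{s+2}\to H^s$ is Fredholm of index zero, its kernel lies in every $H^s_a$,
and it is invertible for large $|z|$ by a Neumann series.

The spaces $\cX_d$ and $\cX_c\cap H^1$ are orthogonal for the form of $L_\omega$.
The space $\cX_d$ contains $\ker L_\omega$ and a negative direction.
The latter follows from $\det d''(\omega)<0$ if $\omega\in\Omega_+$, and from $\sigma(Y_1,Y_2)\ne0$ if $\omega\in\Omega_-$.
So the form is positive definite on $\cX_c\cap H^1$.
It is coercive there, being a compact perturbation of the form of $D_\omega$.
The operator $A_\omega$ is skew-symmetric for it, and $z-A_\omega$ is onto for large real $z$ of both signs. This proves (1).

The eigenvalues of $A_\omega$ on $\cX_c$ are therefore imaginary and nonzero, and (2) follows from Lemma \ref{lem:schur} (1) and \eqref{small}.
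We obtain \eqref{res} for $\alpha=0$.
The identity $\cR=\cR_0+\cR_0V\cR_0+\cR_0V\cR V\cR_0$ gives the general case, and $\pd_\omega\cR=\cR(\pd_\omega A_\omega)\cR$ gives the derivatives.
\end{proof}

Let $\Gamma$ be the line $\Im z=2\rho$, oriented from left to right. On $H^1$ we define
\begin{equation}\label{defPi}
\Pi_\omega=\frac12+\frac1{2\pi\ii}\,{\rm p.v.}\!\int_\Gamma(z-A_\omega)^{-1}\,dz.
\end{equation}
By Lemma \ref{lem:res} and the spectral theorem, the principal value exists strongly.
It does not change if $\Gamma$ is moved within $\rho\le\Im z\le3\rho$.
The operator $\Pi_\omega$ vanishes on $\cX_d$, and on $\cX_c\cap H^1$ it is the spectral projection of $A_\omega$ for the upper half-plane.
The same formula for $-JD_\omega$ gives the constant matrix $\Pi_\infty=\frac12(1+\ii J)$.

\begin{lemma}\label{lem:proj}
{\rm (1)} $\cK_\omega=\Pi_\omega-\Pi_\infty$ is bounded from $H^s_{-a}$ to $H^{s+1}_a$ for every $s$, and is smooth in $\omega\in\Omega_\pm$.

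\noindent{\rm (2)} Put $N_\omega(v)=\ii\,\sigma(\Pi_\omega v,(\Pi_\omega v)^*)$. For real $v\in L^2$ we have
$$\|v\|^2\le CN_\omega(v)+C\sum_{\xi}\sigma(v,\xi)^2,$$
where $\xi$ runs over a real basis of $\cX_d$.
\end{lemma}

\begin{proof}
(1) We have
$$2\pi\ii\,\cK_\omega=\int_\Gamma\cR V\cR_0\,dz,\quad
2\pi\ii\,[\cK_\omega,\Pi_\infty]=\int_\Gamma\cR\,[V,\Pi_\infty]\,\cR\,dz.$$
By \eqref{res} with $r=3/4$, the first integral maps $H^s_{-a}$ to $H^{s+1/2}_a$.
The first order part $-|\phi_\omega|^2\pd_x$ of $V$ commutes with $J$, so $[V,\Pi_\infty]$ has order zero.
By \eqref{res} with $r=1/2$, the second integral maps $H^s_{-a}$ to $H^{s+1}_a$.
Finally, $\Pi_\omega^2=\Pi_\omega$ gives
$$\cK_\omega(1-2\Pi_\infty)=\cK_\omega^2-[\cK_\omega,\Pi_\infty],$$
and $(1-2\Pi_\infty)^2=1$.

(2) By density, and since $\Pi_\omega$ vanishes on $\cX_d$, we may assume that $v\in\cX_c\cap H^1$.
On this space write $A_\omega=\ii\Lambda$, where $\Lambda$ is self-adjoint and invertible for $\langle v_1,v_2\rangle_L=(L_\omega v_1,v_2^*)$.
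Then $\ii\sigma(v_1,v_2^*)=\langle\Lambda^{-1}v_1,v_2\rangle_L$.
Conjugation anticommutes with $\Lambda$, so $N_\omega(v)=\frac12\langle|\Lambda|^{-1}v,v\rangle_L$ for real $v$.
Let $\tilde v$ be the component of $Jv$ in $\cX_c$. By the Cauchy--Schwarz inequality and the $L^2$ boundedness of $\Pi_\omega$,
$$\|v\|^2=\sigma(v,\tilde v)\le2N_\omega(v)^{1/2}N_\omega(\tilde v)^{1/2}\le CN_\omega(v)^{1/2}\|v\|.\qedhere$$
\end{proof}

\section{Approximate solutions}\label{sect3}

\subsection{An almost invariant family}

We use the eight parameters $q=(\omega^+,\omega^-,\theta^+,\theta^-)$, and write
$$(\Delta,w)=\omega^+-\omega^-,\quad(\vt,R)=\theta^+-\theta^-,\quad\eps=e^{-aR}.$$
Here $\omega^\pm\in\Omega_\pm$ and $R$ is large.
For $j=\pm$, we write $T_j=T(\theta^j)$, $x_j=\theta_1^j$, $\phi_j=\phi_{\omega^j}$, and similarly $\mu_j$, $A_j$, $B_j$, $D_j$, $L_j$.
Put $\psi_j=T_j^{-1}T_{-j}\phi_{-j}$ and $\cL_j=L_j-\Delta J\pd_\vt$.
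The free motion of the two waves is the flow of the vector field $Z_0=\sum_j\omega^j\cdot\pd_{\theta^j}$.

Let $F(\omega^+,\omega^-,R,\vt)$ be a trigonometric polynomial in $\vt$, with values in $\R$ or in $\bigcap_sH^s_a$.
For $k\ge1$, we write $F\in\cO_k$ if
$$F=\sum_{l=0}^{k-1}w^lF_l,$$
where $F_l$ and each of its derivatives are $O(R^C\eps^{k-l})$ (in each $H^s_a$).
Orders add under multiplication, and multiplication by $w$ raises the order by one.
The derivatives $\pd_R$ and $\pd_\vt$ preserve $\cO_k$, and $\pd_\omega$ maps $\cO_k$ into $\cO_{\max(k-1,1)}$.
Hence, if $Z$ is a vector field such that $Z-Z_0$ has coefficients in $\cO_2$, then
\begin{equation}\label{slow}
(Z-\Delta\pd_\vt)\,\cO_k\subset\cO_{k+1}.
\end{equation}

Since $f$ is a sum of terms of degrees three and five, we can write
$$f(v_1+v_2)=f(v_1)+f(v_2)+g(v_1,v_2)+g(v_2,v_1),$$
where $g(v_1,v_2)$ collects the mixed monomials in which $v_1$ supplies the majority of the factors.
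Thus $g(v_1,v_2)$ is $f'(v_1)v_2$ plus terms that are cubic in $v_1$ and quadratic in $v_2$.
Note that $e^{-a|x|}e^{-a|x\pm R|}\le\eps$.
So if $v_1$ and $v_2(\cdot\mp R)$ are bounded in every $H^s_a$, each factor of $v_2$ gains a factor $\eps$ in the $H^s_a$ norm of $g(v_1,v_2)$.

\begin{proposition}\label{prop1}
There are real functions $h_\pm\in\cO_1$ and a vector field $Z$ with the following properties.
The coefficients of $Z-Z_0$ belong to $\cO_2$ and do not depend on $\vt$.
The functions $u_j=T_j(\phi_j+h_j)$ satisfy
\begin{gather}
r_j:=T_j^{-1}\{Zu_j-X(u_j)-g(u_j,u_{-j})\}\in\cO_K,\label{resid}\\
h_j-h_j^1\in\cO_2,\quad\mbox{where}\quad h_j^1=-\cL_j^{-1}B_j\psi_j.\label{h1}
\end{gather}
In particular, $U=u_++u_-$ satisfies $ZU-X(U)=T_+r_++T_-r_-$.
\end{proposition}

\begin{proof}
For $h_j=0$ and $Z=Z_0$, we have $r_j=JB_j\psi_j+\cO_2\in\cO_1$.
Suppose that $h_j\in\cO_1$, that $Z$ has the stated form, and that $r_j\in\cO_k$. We solve
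\begin{equation}\label{homol}
(\Delta\pd_\vt-A_j)\tilde h_j+T_j^{-1}\zeta(T_j\phi_j)=-r_j\quad(j=\pm)
\end{equation}
for a vector field $\zeta$ with coefficients independent of $\vt$, and for $\tilde h_j$ with $\Av\tilde h_j$ $\sigma$-orthogonal to $\cX_0$.
The second term in \eqref{homol} is the element of $\cX_0$ whose coordinates are the components of $\zeta$ along $\pd_{\theta^j}$ and $\pd_{\omega^j}$.
On the Fourier mode $e^{\ii l\vt}$ with $l\ne0$, we use $(\ii l\Delta-A_j)^{-1}$, which exists by \eqref{small}.
On the mean, the component in $\cX_0$ determines $\zeta$.
On the $\sigma$-orthogonal complement of $\cX_0$, the resolvent is analytic at $z=0$, and Cauchy's formula extends \eqref{res} to this point.
Thus \eqref{homol} has a unique solution. It is real, and $\tilde h_j,\zeta\in\cO_k$.
In the first step, $\Av\psi_j=0$ and $\Delta\pd_\vt-A_j=J\cL_j$ show that $\zeta\in\cO_2$ and $\tilde h_j-h^1_j\in\cO_2$.

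We replace $(h_j,Z)$ by $(h_j+\tilde h_j,Z+\zeta)$. We have
$$T_j^{-1}Z_0(T_j\tilde h_j)-X'(\phi_j)\tilde h_j=(\Delta\pd_\vt-A_j)\tilde h_j+w\pd_R\tilde h_j.$$
By \eqref{homol}, the new residual is therefore the sum of
$$w\pd_R\tilde h_j,\quad T_j^{-1}(Z-Z_0)(T_j\tilde h_j),\quad T_j^{-1}\zeta\big(T_j(h_j+\tilde h_j)\big),$$
of terms from $f$ that contain $\tilde h_j$ and another factor $h_j$ or $\tilde h_j$,
and of terms from $g$ that contain $\tilde h_+$ or $\tilde h_-$.
All of them belong to $\cO_{k+1}$. We stop after $K-1$ steps.
\end{proof}

Let $\lambda\cdot q$ be obtained from $q$ by replacing $\omega^j$ with $(\lambda^2\omega^j_0,\lambda\omega^j_1)$
and $\theta^j$ with $(\theta^j_0,\theta^j_1/\lambda)$.
Each step above has a unique solution, so the construction commutes with scaling.
We extend $U$ and $Z$ to all scaled points, so that $U(\lambda\cdot q)=S_\lambda U(q)$ and $Z$ is homogeneous of degree two, as $Z_0$ is.
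Estimates involving $R$, $\eps$ and $\cO_k$ always refer to points with $\omega^\pm\in\Omega_\pm$.

\subsection{Motion of the parameters}

From now on, $\Av$ is the mean over the two phases $\theta_0^\pm$. It commutes with $Z$. We define
$$I_\pm=-\tfrac12\Av\sigma(\pd_{\theta_0^\pm}U,U),\quad\cP=\Av Q_1(U),\quad\cE=\Av E(U).$$
Let $\pd_{\rm tr}=\pd_{x_+}+\pd_{x_-}$, so that $\pd_{\rm tr}U=-\pd_xU$.
For any vector field $\pd$ whose coefficients do not depend on the phases, we have
\begin{equation}\label{diff}
\begin{gathered}
\pd I_\pm=-\Av\sigma(\pd_{\theta_0^\pm}U,\pd U),\quad\pd\cP=-\Av\sigma(\pd_{\rm tr}U,\pd U),\\
\pd\cE=\Av\sigma(X(U),\pd U).
\end{gathered}
\end{equation}
The first identity uses integration by parts in $\theta_0^\pm$.
Take $\pd=Z$, and use \eqref{resid} and $\pd_{\theta_0^\pm}\cE=\pd_{\rm tr}\cE=0$. This gives four approximate conservation laws:
\begin{equation}\label{cons}
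ZI_+,\ ZI_-,\ Z\cP,\ Z\cE\in\cO_K.
\end{equation}
Put $p_j=Q_1(\phi_j)$. The functions $h^1_j$, and the pairings of $T_+\phi_+$ with $T_-\phi_-$, have mean zero. Hence
\begin{equation}\label{expand}
\begin{gathered}
I_j=Q_0(\phi_j)+\cO_2,\quad\cP=p_++p_-+\cO_2,\\
\Av Q_1(u_j)=p_j+\cO_2,\quad\cE=E(\phi_+)+E(\phi_-)+\cO_1.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:force}
There is $k_0>0$ such that, as $R\to\infty$ with $|\omega^\pm-\hat\omega^\pm|\le\eps$,
$$Zp_-\sim-k_0e^{-2\mu R},\quad Z\omega_1^+\sim\frac{k_0}{m(\tau_+)}e^{-2\mu R}.$$
\end{lemma}

\begin{proof}
In this region, elements of $\cO_3$ are $O(R^C\eps^3)=o(e^{-2\mu R})$, since $3a>2\mu$.
By \eqref{slow}, \eqref{resid}, \eqref{expand} and the identity $(Q_1'(v),X(v))=0$,
$$Zp_-=\Av\big(J\pd_xu_-,g(u_-,u_+)\big)+\cO_3.$$
We expand the right-hand side in the frame of $\phi_-$. Modulo $\cO_3$, there are three kinds of terms.

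First, the term $(J\pd_x\phi_-,f'(\phi_-)\psi_-)$ has mean zero.

Second, there are terms with two factors $\psi_-$ and four factors $\phi_-$,
and terms with one factor $\psi_-$, one factor $h^1_-$ and at least two factors $\phi_-$.
Since $\mu_+<2\mu_-$, the product of $\psi_-$ and two factors $\phi_-$ is $O(e^{-\mu_+R})$ in $L^2$, also when the factors are differentiated.
By \eqref{h1}, $\|h^1_-\|_{H^1}=O(e^{-\mu_+R})$.
So these terms are $O(e^{-2\mu_+R})=o(e^{-2\mu R})$.

Third, there is the term with $h_+^1$. Since $L_-\pd_x\phi_-=0$, it equals
$$\Av\big(J\pd_x\phi_-,-JB_-T_-^{-1}T_+h_+^1\big)=\Av(D_-\pd_x\psi_+,h^1_+).$$
We have $\psi_+=e^{-i\vt}\phi_-(x+R)$, so $J\pd_\vt\psi_+=\psi_+$ and
$$D_-\pd_x\psi_+=(\cL_+-B_+-wJ\pd_x)\pd_x\psi_+.$$
The part with $w$ contributes an element of $\cO_3$. By \eqref{h1} and \eqref{defB}, we obtain
$$Zp_-=-\cB(\psi_+,\pd_x\psi_+)+o(e^{-2\mu R}).$$

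By \eqref{sol}, after a translation of $\vt$, the function $e^{\mu_-R}\psi_+$ converges pointwise to $c_2\psi_0$ for some $c_2>0$.
The same holds for its derivatives in $x$, and all of them are $O(e^{-\mu_-x})$. Also $(\mu_--\mu)R\to0$.
By dominated convergence,
$$e^{2\mu R}Zp_-\to-c_2^2\,\cB(\psi_0,\pd_x\psi_0)=\mu c_2^2\,\cB(\psi_0,\psi_0)=:-k_0.$$
Here we used $\pd_x\psi_0=-\mu\psi_0-\frac12\pd_\vt\psi_0$ and $\cB(\psi_0,\pd_\vt\psi_0)=0$.
Lemma \ref{lem:sign} gives $k_0>0$.

Finally, \eqref{slow}, \eqref{cons} and \eqref{expand} show that $ZQ_0(\phi_+)$ and $Z(p_++p_-)$ belong to $\cO_3$.
The second assertion now follows from \eqref{values}.
\end{proof}

Consider the slice $\omega_1^+=1$. The map
$$(\omega_0^+,\omega^-)\mapsto\big(Q_0(\phi_+),Q_0(\phi_-),p_++p_-\big)$$
has Jacobian $\pd_{\omega_0}Q_0(\phi_+)\det d''(\omega^-)\ne0$.
By \eqref{expand}, for large $R$ we may use $I=(I_+,I_-)$ and $p=\cP$ as coordinates in place of $(\omega_0^+,\omega^-)$.
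They range over a fixed neighborhood of $(\hat I,0)$, where $\hat I_\pm=Q_0(\phi_{\hat\omega^\pm})$,
and all derivatives of the change of coordinates are bounded. We write $\cE=\cH(I,p,R)$ on the slice.

\begin{lemma}\label{lem:energy}
As $R\to\infty$ with $I=\hat I$ and $|p|\le\eps^2$, we have $|\omega^\pm-\hat\omega^\pm|=O(R^C\eps^2)$ and
$$\pd_R\cH\sim k_0e^{-2\mu R},\quad\cH=-(1+o(1))\,p-(1+o(1))\frac{k_0}{2\mu}e^{-2\mu R}.$$
\end{lemma}

\begin{proof}
By \eqref{expand}, $\sum_j|\omega^j-\hat\omega^j|\le C|p|+CR^C\eps(\eps+|w|)$.
The term with $w$ is absorbed by the left-hand side, which gives the first assertion.

In the new coordinates, the derivative in $R$ is $\pd=-\pd_{x_-}+O(R^C\eps^2)\cdot\pd_\omega$, where $\omega=(\omega^+,\omega^-)$.
By \eqref{diff}, $\pd_R\cH=\Av\sigma(ZU,\pd U)+O(R^C\eps^K)$. We insert
$$Z=\sum_j(Z\theta_0^j)\pd_{\theta_0^j}+(Zx_+)\pd_{\rm tr}-(ZR)\pd_{x_-}+Z\omega\cdot\pd_\omega.$$
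The terms with $\pd_{\theta_0^j}$ and $\pd_{\rm tr}$ drop out by \eqref{diff}, because $\pd I_\pm=\pd\cP=0$.
Moreover $ZR$ and $Z\omega$ are $O(R^C\eps^2)$, and $\sigma(\pd_{x_-}U,\pd_{x_-}U)=0$.
Hence, by \eqref{jordan} and with $e_1=-\pd_x\phi_-$,
$$\pd_R\cH=\sigma(e_1,Z\omega^-\cdot\pd_{\omega^-}\phi_-)+O(R^C\eps^3)=-Zp_-+O(R^C\eps^3).$$
Lemma \ref{lem:force} gives the formula for $\pd_R\cH$.

By \eqref{values}, $\cH(\hat I,0,R)\to E(\phi_{\hat\omega^+})+E(\phi_{\hat\omega^-})=0$ as $R\to\infty$.
In the same limit, a variation of $p$ with $I$ fixed leaves $\omega^+$ and $Q_0(\phi_-)$ fixed.
Since $E'(\phi_-)=-\omega_0^-Q_0'(\phi_-)-\omega_1^-Q_1'(\phi_-)$, we get $\pd_p\cH\to-1$.
Integration in $R$ and then in $p$ gives the formula for $\cH$.
\end{proof}

\begin{proposition}\label{prop2}
There is an absolute constant $C_0$, independent of $K$ and $\delta$, with the following property.
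Assume that $p_0<0$, or that $p_0=0$ and $E_0<0$.
Then there are a curve $q(t)$, $0\le t<\Tm$, with $\lambda(t):=\omega_1^+(t)\to\infty$,
and real functions $\xi_1(t),\dots,\xi_8(t)$, such that the following holds for $U(t)=U(q(t))$ as $t\to\Tm$.
\begin{description}
\item[{\rm (1)}] $\dot\lambda\sim-c_\delta(p_0\lambda^2+E_0\lambda)$.
At the point $\lambda^{-1}\cdot q(t)$, we have $e^{-2\mu R}\asymp\dot\lambda/\lambda^3$ and $|\omega^\pm-\hat\omega^\pm|\le\eps$.
\item[{\rm (2)}] The following quantities are $O(\lambda^{C_0-K/3})$:
\begin{gather*}
|\dot q-Z(q)|,\quad|E(U)-E_0|,\quad|Q_1(U)-p_0|,\\
\|\pd_tU-X(U)\|,\quad\|\pd_t\xi_k-X'(U)\xi_k\|.
\end{gather*}
\item[{\rm (3)}] $\|\xi_k\|=O(\lambda^{C_0})$.
The $\xi_k$ and the eight partial derivatives $\pd_qU$ are linear combinations of each other, with coefficients $O(\lambda^{C_0})$.
\end{description}
\end{proposition}

\begin{proof}
Write $q=\lambda\cdot\tilde q$, where $\tilde q$ lies on the slice and has coordinates $(I,p,R)$. Then
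$$\mathbf c(q):=(I_+,I_-,\cP,\cE)(q)=\big(I,\lambda p,\lambda^2\cH(I,p,R)\big).$$
For large $\lambda$, the number $\beta=-p_0/\lambda-E_0/\lambda^2$ is positive.
Consider the interval of those $R$ for which $\beta/2\le k_0e^{-2\mu R}/(2\mu)\le2\beta$. There we have $|p_0|/\lambda\le\eps^2$.
By Lemma \ref{lem:energy}, the equation $\cH(\hat I,p_0/\lambda,R)=E_0/\lambda^2$ has exactly one root $R(\lambda)$ in this interval,
and $k_0e^{-2\mu R(\lambda)}\sim2\mu\beta$.
Let $\Sigma$ be the set of the corresponding points $q$, with $\Theta=(\theta_0^+,\theta_0^-,x_+)$ arbitrary.
On $\Sigma$ we have $\mathbf c=(\hat I,p_0,E_0)$ and
\begin{equation}\label{sizes}
R\asymp\log\lambda,\quad\eps\le C\lambda^{-9/20},\quad\pd_R\cH\ge C^{-1}\lambda^{-2}.
\end{equation}
In particular, $(\mathbf c,\lambda,\Theta)$ are coordinates near $\Sigma$. We define a vector field $Z'$ there by
$$Z'\mathbf c=0,\quad Z'\lambda=Z\lambda,\quad Z'\Theta=Z\Theta,$$
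and let $q(t)$ be a maximal forward integral curve of $Z'$ in $\Sigma$.
By Lemma \ref{lem:force} and scaling, $\dot\lambda\sim c_\delta\lambda^3\beta$.
This proves (1), and it shows that $\dot\lambda\ge\lambda/C$.

Call a quantity {\em tame} if it is $O(\lambda^{C'})$ on $\Sigma$ with an absolute exponent $C'$.
The implied constant may depend on $K$, $\delta$, $p_0$ and $E_0$.
On the slice, the functions $U$, $\cH$ and the coefficients of $Z$ have bounded derivatives in $(I,p,R,\Theta)$.
Passing to the coordinates $(\mathbf c,\lambda,\Theta)$ and rescaling only introduces powers of $\lambda$, $R$ and $1/\pd_R\cH$,
which are determined by the number of derivatives.
So, by \eqref{sizes}, the first and second derivatives of $q$, $U$, $Z\lambda$ and $Z\Theta$ in these coordinates are tame.
Next, $Z-Z'=Z\mathbf c\cdot\pd_{\mathbf c}$.
By \eqref{cons} and \eqref{resid}, the vector field $Z-Z'$, the function $Z'U-X(U)$ and its first derivatives
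are bounded by a tame quantity times $R^C\eps^{K-1}=O(\lambda^{1-K/3})$.

Let $(\mathbf c',\lambda',\Theta')$ solve the variational equation of $Z'$ along $q(t)$.
Since $Z\lambda$ and $Z\Theta$ do not depend on $\Theta$, the vector $\mathbf c'$ is constant and
$$\frac d{dt}\frac{\lambda'}{\dot\lambda}=\frac{\pd_{\mathbf c}(Z\lambda)\cdot\mathbf c'}{\dot\lambda},\quad
\frac d{dt}\Theta'=\pd_{\mathbf c}(Z\Theta)\,\mathbf c'+\pd_\lambda(Z\Theta)\,\lambda'.$$
Time integrals of tame quantities are tame, because $\dot\lambda\ge\lambda/C$.
So the fundamental matrix is tame and triangular, with diagonal entries $1$ and $\dot\lambda(t)/\dot\lambda(0)$. Its inverse is also tame.
Let $\xi_k$ be the derivative of $U$ along its $k$-th column.
Then $\pd_t\xi_k-X'(U)\xi_k$ is the derivative of $Z'U-X(U)$ along that column.
This proves (3), and all of (2) except the bounds for $E$ and $Q_1$.

Finally, let $F$ be $E(U)-\cE$ or $Q_1(U)-\cP$. Then $F\in\cO_1$, $\Av F=0$ and $ZF\in\cO_K$.
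If $F\in\cO_k$ with $k<K$, then \eqref{slow} gives $\Delta\pd_\vt F\in\cO_{k+1}$, and so $F\in\cO_{k+1}$.
Hence $F\in\cO_K$, which gives the remaining bounds.
\end{proof}

By \eqref{const}, the errors in Proposition \ref{prop2} (2) are $O(\lambda^{-2n})$. It follows that
\begin{equation}\label{speeds}
\dot\theta_0^\pm\sim\hat\omega_0^\pm\lambda^2,\quad\dot x_\pm\sim\lambda,\quad C^{-1}\le\dot\lambda/\lambda=o(\lambda^2).
\end{equation}
Let $Y_1$, $Y_2$ and $\nu$ be taken at $\hat\omega^-$, and put $\cY_k(t)=T(\theta^-(t))S_{\lambda(t)}Y_k$.
By \eqref{speeds} and the exponential decay of $Y_k$,
\begin{equation}\label{eqY}
\|\pd_t\cY_k-X'(U)\cY_k-(-1)^k\nu\lambda^2\cY_k\|=o(\lambda^2),\quad k=1,2.
\end{equation}

\section{An almost conserved quadratic form}\label{sect4}

The aim of this section is the following result.

\begin{proposition}\label{prop3}
For $t$ near $\Tm$ there are operators $\Pi(t)$, strongly $C^1$ in $t$ on every $H^s$ and uniformly bounded on $L^2$, such that
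\begin{equation}\label{almost}
\|\pd_t\Pi-[X'(U),\Pi]\|_{L^2\to L^2}=o(\dot\lambda/\lambda).
\end{equation}
Moreover, for real $v\in L^2$, the form $N(t,v)=\ii\,\sigma(\Pi v,(\Pi v)^*)$ satisfies
\begin{equation}\label{coer}
\|v\|^2\le C\Big\{N(t,v)+\sum_{k=1}^2\sigma(v,\cY_k)^2+\lambda^{2C_0}\sum_{k=1}^8\sigma(v,\xi_k)^2\Big\}.
\end{equation}
\end{proposition}

We first work at points $q$ with $\omega^\pm\in\Omega_\pm$. Put $\alpha=a/2$ and
$$\varpi_j=e^{-\alpha\langle x-x_j\rangle},\quad W=(\varpi_++\varpi_-)^{-1},\quad
\chi_\pm=\chi\big(\pm\omega_1^+(x-\tfrac{x_++x_-}2)\big),$$
where $\chi$ is smooth, $\chi(y)+\chi(-y)=1$, and $\chi(y)=0$ for $y\le-1$. Then
\begin{equation}\label{weights}
W\varpi_j\le1,\quad|\chi_j|W^{-1}\le C\varpi_j,\quad\varpi_+\varpi_-\le\eps^{1/2}.
\end{equation}
The derivatives of the left-hand sides (without the absolute value) obey the same bounds up to constants,
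so these bounds also hold for the norms of multipliers on every $H^s$.

We consider families $F(q)$ of operators that are trigonometric polynomials in $\theta_0^\pm$,
and that are conjugated by $T(\theta)$ when $\theta$ is added to both $\theta^+$ and $\theta^-$.
For $k\ge0$, we write $F\in\Psi^\iota_k$ if $F$ is a finite sum of terms $w^lF_l$ with
$$\|W(\pd_q^\kappa F_l)W\|_{H^s\to H^{s-\iota-|\kappa|}}\le CR^C\eps^{\max(k-l,0)/2}$$
for every $s$ and every multi-index $\kappa$.
Both indices add under composition, and multiplication by $\Pi_\infty$ preserves each class.
Since $Z-Z_0$ has coefficients in $\cO_2$, it maps $\Psi^{-1}_k$ into $\Psi^0_{k+1}$.

Let $V=f'(U)$ and $V_j=f'(T_j\phi_j)$, so that $X'(U)=J\pd_x^2+V$. We use the derivation
$$\cD F=ZF-[X'(U),F].$$
Our first approximation is
$$\Pi^0=\Pi_\infty+\cK_++\cK_-,\quad\cK_j=T_j\cK_{\omega^j}T_j^{-1}\in\Psi_0^{-1}.$$
Since each $\Pi_\infty+\cK_j$ is a projection, \eqref{weights} gives
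\begin{equation}\label{idem}
(\Pi^0)^2-\Pi^0=\cK_+\cK_-+\cK_-\cK_+\in\Psi_1^{-1}.
\end{equation}

\begin{lemma}\label{lem:hom}
{\rm (1)} $\cD\Pi^0\in\Psi^0_1$.

\noindent{\rm (2)} Let $F\in\Psi^0_k$, and assume that the families $T_j^{-1}FT_l$ have degree at most $n_0$ in $\vt$.
Then there is $G\in\Psi^{-1}_k$ such that $\cD G-[F,\Pi^0]\in\Psi^0_{k+1}$.
\end{lemma}

\begin{proof}
The operator $V-V_j$ is of first order.
Each term in its coefficients contains either a factor $T_jh_j$ with $h_j\in\cO_1$, or a factor $u_{-j}=O(\varpi_{-j}^2)$.
By \eqref{weights}, $W\varpi_{-j}^2\varpi_j\le\eps^{1/2}$. We obtain the following rule.
\begin{quote}
$(*)$ If an element of $\Psi^{-1}_k$ carries the weight $\varpi_j$ on one side,
then its product with $V-V_j$ on that side belongs to $\Psi^0_{k+1}$.
\end{quote}

(1) Since $\Pi_{\omega^j}$ commutes with $A_j$, we have $Z_0\cK_j=[J\pd_x^2+V_j,\Pi_\infty+\cK_j]$. Therefore
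$$\cD\Pi^0=\sum_j\big\{(Z-Z_0)\cK_j-[V-V_j,\cK_j]\big\}-[V-V_+-V_-,\Pi_\infty].$$
The sum belongs to $\Psi^0_1$ by $(*)$.
The last commutator is a multiplication operator, because the first order terms commute with $J$.
Each of its terms contains either both $u_+$ and $u_-$, or $T_jh_j$ and another factor that is $O(\varpi_j^2)$.
Since $W^2\varpi_+^2\varpi_-^2\le\eps^{1/2}$ and $W^2\varpi_j^2\le1$, it also belongs to $\Psi^0_1$.

(2) For $j,l\in\{+,-\}$, we expand
$$T_j^{-1}\chi_jF\chi_lT_l=\sum_{|r|\le n_0}F_{jlr}e^{\ii r\vt}.$$
By \eqref{weights}, the coefficients satisfy the bounds that define $\Psi^0_k$, as operators from $H^s_{-\alpha}$ to $H^s_\alpha$. Put
$$G_{jlr}=\frac1{2\pi\ii}\int_\Gamma(z+\ii r\Delta-A_j)^{-1}F_{jlr}(z-A_l)^{-1}\,dz.$$
By \eqref{small}, the shifted line lies in $\rho\le\Im z\le3\rho$.
We apply \eqref{res} with a gain of half a derivative for each resolvent.
The integral then converges absolutely and maps $H^s_{-\alpha}$ to $H^{s+1}_\alpha$. Thus
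$$G=\sum_{j,l,r}G^{jlr}\in\Psi_k^{-1},\quad G^{jlr}=e^{\ii r\vt}\,T_jG_{jlr}T_l^{-1}.$$
By \eqref{defPi},
$$\ii r\Delta G_{jlr}-A_jG_{jlr}+G_{jlr}A_l=F_{jlr}\Pi_{\omega^l}-\Pi_{\omega^j}F_{jlr}.$$
On the other hand,
\begin{align*}
&Z_0G^{jlr}-(J\pd_x^2+V_j)G^{jlr}+G^{jlr}(J\pd_x^2+V_l)\\
&=e^{\ii r\vt}\,T_j\big\{\ii r\Delta G_{jlr}-A_jG_{jlr}+G_{jlr}A_l+w\pd_RG_{jlr}\big\}T_l^{-1}.
\end{align*}
The term with $w$ belongs to $\Psi^0_{k+1}$.
So do the errors made by replacing $Z_0$ with $Z$ and, by $(*)$, $V_j$ and $V_l$ with $V$.
Summing, we get modulo $\Psi^0_{k+1}$
$$\cD G\equiv F\Big(\Pi_\infty+\sum_l\chi_l\cK_l\Big)-\Big(\Pi_\infty+\sum_j\cK_j\chi_j\Big)F.$$
Finally, $W^{-1}|1-\chi_j|\varpi_j\le C\eps^{1/2}$ by \eqref{weights}, so the cutoffs may be removed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Suppose that $\Pi-\Pi^0\in\Psi_1^{-1}$ and $F:=\cD\Pi\in\Psi^0_k$ with $k\ge1$.
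By \eqref{idem}, $\Pi^2-\Pi\in\Psi^{-1}_1$. Let $G$ be given by Lemma \ref{lem:hom} (2), and put
$$\Pi'=3\Pi^2-2\Pi^3+[\Pi,G].$$
Then $\Pi'-\Pi=(\Pi^2-\Pi)(1-2\Pi)+[\Pi,G]\in\Psi_1^{-1}$. Modulo $\Psi^0_{k+1}$, we have
\begin{align*}
&\cD(3\Pi^2-2\Pi^3)\equiv\Pi F+F\Pi-2\Pi F\Pi,\\
&\cD[\Pi,G]=[F,G]+[\Pi,\cD G]\equiv[\Pi,[F,\Pi]]\equiv2\Pi F\Pi-\Pi F-F\Pi.
\end{align*}
Hence $\cD\Pi'\in\Psi^0_{k+1}$.
Starting from $\Pi^0$, after five steps we obtain $\Pi$ with $\Pi-\Pi^0\in\Psi_1^{-1}$ and $\cD\Pi\in\Psi^0_6$.

The integrals do not change when $\Gamma$ is slightly moved, so the construction commutes with scaling.
We extend it by $\Pi(\lambda\cdot q)=S_\lambda\Pi(q)S_\lambda^{-1}$, and put $\Pi(t)=\Pi(q(t))$.
Since $\Pi-\Pi_\infty\in\Psi_0^{-1}$, the first derivatives of $\Pi$ in $q$ are bounded on every $H^s$.
By Proposition \ref{prop2}, the left-hand side of \eqref{almost} is at most
$$C\lambda^2R^C\eps^3+C\lambda^{2-2n}=o(\lambda^2e^{-2\mu R})=o(\dot\lambda/\lambda).$$

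To prove \eqref{coer}, we rescale to $\lambda=1$.
Let $v_+$ and $v_-$ be the restrictions of $v$ to the right and to the left of $(x_++x_-)/2$.
On $L^2$ we have $\Pi=\Pi^0+o(1)$, and $\cK_j$ is localized near $x_j$ on both sides.
Also $\ii\sigma(\Pi_\infty v,(\Pi_\infty v)^*)=\frac12\|v_+\|^2+\frac12\|v_-\|^2$. Therefore
$$N(t,v)=\sum_jN_{\hat\omega^j}(T_j^{-1}v_j)+o(1)\|v\|^2.$$
We apply Lemma \ref{lem:proj} (2) to each term.
For $\xi\in\cX_d$, we have $\sigma(v_j,T_j\xi)=\sigma(v,T_j\xi)+o(1)\|v\|$.
The eight functions $T_je_k$ and $T_j\pd_{\omega_k}\phi_j$ agree with the partial derivatives $\pd_qU$ up to $o(1)$ in $L^2$.
We absorb the errors and return to the original scale, which multiplies these derivatives by factors $O(\lambda^2)$.
Then Proposition \ref{prop2} (3) gives \eqref{coer}, provided $C_0$ was chosen larger by $2$ than that proposition requires, as we may assume.
\end{proof}

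\section{Proofs of the theorems}\label{sect5}

\subsection{From approximate solutions to exact ones}

\begin{proposition}\label{prop4}
Let $U(t)$ be as in Proposition \ref{prop2}.
There are $t_0<\Tm$ and a solution $u\in C([t_0,\Tm),H^1(\R))$ of \eqref{dnls} such that
\begin{equation}\label{final}
\|u-U\|\le\lambda^{-n},\quad\|\pd_x(u-U)\|\le C\lambda^{1-n/2}.
\end{equation}
\end{proposition}

\begin{proof}
We choose a small $\eta>0$, and then $t_0$ close to $\Tm$.
In this proof, $C$ does not depend on $\eta$, and $o(1)$ tends to zero as $t_0\to\Tm$, uniformly in all other parameters.

{\em Step 1. Final data.}
Let $t_1\in(t_0,\Tm)$ and $\lambda_1=\lambda(t_1)$.
After rescaling to $\lambda=1$, the Gram matrix for $\sigma$ of the ten functions $\pd_qU$, $\cY_1$, $\cY_2$ converges to an invertible matrix.
So there is a real $\cY$ with $\|S_{\lambda_1}^{-1}\cY\|_{H^1}\le C$ such that, at time $t_1$,
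$$\sigma(\cY,\cY_1)=1,\quad\sigma(\cY,\cY_2)=0,\quad\sigma(\cY,\xi_k)=0\quad(1\le k\le8).$$
For $s\in[-1,1]$, let $u$ be the solution of \eqref{dnls} with $u(t_1)=U(t_1)+s\eta\lambda_1^{-n}\cY$.
Put $v=u-U$ and $a_k=\lambda^n\sigma(v,\cY_k)$. We work on an interval $[t',t_1]\subset[t_0,t_1]$ on which $u$ exists and
\begin{equation}\label{boot}
\|v\|\le\lambda^{-n},\quad|a_1|\le\eta.
\end{equation}

{\em Step 2. The derivative of $v$.}
Let $\tilde v=S_\lambda^{-1}v$ and $\tilde U=S_\lambda^{-1}U$.
By the conservation of energy and Proposition \ref{prop2} (2), $|E(\tilde U+\tilde v)-E(\tilde U)|\le C\lambda^{-n}$.
The function $\tilde U$ is bounded in $H^2$, and $\|\tilde v\|_{L^\infty}^2\le\|\tilde v\|\|\pd_x\tilde v\|$. Expanding the energy, we get
$$E(\tilde U+\tilde v)-E(\tilde U)\ge\tfrac12\|\pd_x\tilde v\|^2-C\|\tilde v\|\big(1+\|\pd_x\tilde v\|^2\big).$$
Hence $\|\pd_x\tilde v\|\le C\lambda^{-n/2}$.
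Thus \eqref{boot} implies \eqref{final}, and $u$ cannot blow up while \eqref{boot} holds. Moreover,
$$\|f(\tilde U+\tilde v)-f(\tilde U)-f'(\tilde U)\tilde v\|\le C\|\tilde v\|_{L^\infty}\|\tilde v\|_{H^1}\le C\lambda^{-5n/4}.$$
Therefore
\begin{equation}\label{eqv}
\|\pd_tv-X'(U)v\|\le C\lambda^{2-5n/4}.
\end{equation}

{\em Step 3. Improvement of the $L^2$ bound.}
The symmetry of $E''(U)$ gives
$$\sigma(X'(U)v_1,v_2)+\sigma(v_1,X'(U)v_2)=0,\quad v_1,v_2\in H^1.$$
The functions $v$ and $\Pi v$ are continuous in $H^1$ and $C^1$ in $H^{-1}$.
So \eqref{eqv}, \eqref{almost} and Proposition \ref{prop2} yield
$$\Big|\frac d{dt}N(t,v)\Big|\le o(1)\frac{\dot\lambda}\lambda\lambda^{-2n}+C\lambda^{2-9n/4},\quad
\Big|\frac d{dt}\sigma(v,\xi_k)\Big|\le C\lambda^{C_0+2-5n/4}.$$
We integrate from $t$ to $t_1$, using $\dot\lambda/\lambda\ge1/C$ and $n/4>2C_0+2$. This gives
$$|N(t,v)|\le(C\eta^2+o(1))\lambda^{-2n},\quad\lambda^{C_0}|\sigma(v,\xi_k)|=o(1)\lambda^{-n}.$$
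In the same way, \eqref{speeds}, \eqref{eqY} and \eqref{eqv} give
\begin{equation}\label{hyp}
\dot a_1=-\lambda^2(\nu a_1+o(1)),\quad\dot a_2=\lambda^2(\nu a_2+o(1)).
\end{equation}
Since $a_2(t_1)=0$, it follows that $a_2=o(1)$ on $[t',t_1]$. By \eqref{coer} and our choice of $\eta$ and $t_0$,
$$\|v\|^2\le(C\eta^2+o(1))\lambda^{-2n}\le\tfrac14\lambda^{-2n}.$$

{\em Step 4. Shooting.}
By Step 3, as $t$ decreases, \eqref{boot} can fail only through $|a_1|=\eta$.
At such a time, \eqref{hyp} gives $\frac d{dt}|a_1|^2<0$, so the exit is transversal.
Suppose that for every $s\in[-1,1]$ an exit occurs in $(t_0,t_1]$.
Then the value of $a_1/\eta$ at the exit time is a continuous map from $[-1,1]$ to $\{-1,1\}$.
It fixes $\pm1$, because $a_1(t_1)=s\eta$. This is impossible.
Hence for some $s$ the solution satisfies \eqref{final} on $[t_0,t_1]$.

{\em Step 5. Passage to the limit.}
Let $u_l$ be such solutions for a sequence of final times tending to $\Tm$.
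For each $t<\Tm$, they are bounded in $C([t_0,t],H^1)$ for large $l$. The identity
$$\pd_t|u_l|^2+\pd_x\big\{2\Im(\overline{u_l}\,\pd_xu_l)+\tfrac12|u_l|^4\big\}=0$$
and \eqref{final} show that
$$\int_{|x|>2L}|u_l(t_0)|^2\,dx\le2\int_{|x|>L}|U(t)|^2\,dx+2\lambda(t)^{-2n}+\frac{C(t)}L.$$
Thus a subsequence of $u_l(t_0)$ converges in $L^2$ to some $u_0\in H^1$. Let $u$ be the solution with $u(t_0)=u_0$.
On compact subintervals of $[t_0,\Tm)$ where $u$ exists, integration by parts gives
$$\frac d{dt}\|u_l-u\|^2\le C\big(1+\|\pd_xu_l\|_{L^\infty}+\|\pd_xu\|_{L^\infty}\big)\|u_l-u\|^2,$$
with $C$ depending on the interval. By the local theory, the coefficient is bounded in $L^1$ in time.
Hence $u_l(t)\to u(t)$ in $L^2$ and weakly in $H^1$.
So $u$ satisfies \eqref{final}, and therefore it exists on all of $[t_0,\Tm)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
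Let $u$ be given by Proposition \ref{prop4}, and translate time so that $t_0=0$.
By \eqref{final}, $E(u)-E(U)$ and $Q_1(u)-Q_1(U)$ are $O(\lambda^{2-n/2})=o(1)$.
So $E(u)=E_0$ and $Q_1(u)=p_0$.

By Proposition \ref{prop2} (1), $\dot\lambda\sim c_\delta|p_0|\lambda^2$ if $p_0<0$, and $\dot\lambda\sim c_\delta|E_0|\lambda$ if $p_0=0$.
Together with $\dot x_\pm\sim\lambda$, this gives the assertions on $\Tm$, $\lambda$ and $x_\pm$.

The functions $\phi_j+h_j$ converge to $\phi_{\hat\omega^j}$ in $H^1_a$, and $\|u-U\|_{H^1}\to0$ by \eqref{final}.
Moreover, $x_+-x_-=R/\lambda$, and $e^{-2\mu R}\asymp\dot\lambda/\lambda^3$. Hence
\begin{equation}\label{dist}
x_+-x_-\sim\frac{\log\lambda}{2\mu\lambda}\quad\mbox{if }p_0<0,\qquad
x_+-x_-\sim\frac{\log\lambda}{\mu\lambda}\quad\mbox{if }p_0=0.
\end{equation}
The two norms in Definition \ref{def1} therefore tend to zero.
Thus $u$ is a runaway pair. Note that in Theorem \ref{thm2} the distance law of Definition \ref{def1} must be read
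in the second form of \eqref{dist}, with $\mu$ in place of $2\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{lem:pair} (1), the values $M(\delta)$ with $\delta<\delta_0$ cover an open interval.
So every large $M$ equals $\ell M(\delta)$ for some integer $\ell$ and some $\delta<\delta_0$.
Let $U^1,\dots,U^\ell$ be given by Proposition \ref{prop2} with $E_0=0$ and $p_0=-1,\dots,-\ell$.
We translate them in time so that they have the same $\Tm$.
Their scales are all comparable to $\lambda=(\Tm-t)^{-1}$.
Their centers are at mutual distances at least $C^{-1}\log\lambda$, because the values of $p_0$ are distinct.
The functions $U^i$, $\xi_k^i$, $\cY_k^i$ and the operators $\Pi^i-\Pi_\infty$ are exponentially localized at scale $1/\lambda$.
Hence all products of objects from different pairs are smaller than any negative power of $\lambda$.

Put $U=\sum_iU^i$ and $\Pi=\Pi_\infty+\sum_i(\Pi^i-\Pi_\infty)$.
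It follows that the bounds for $U$ and $\xi_k^i$ in Proposition \ref{prop2} (2), as well as \eqref{eqY} and \eqref{almost}, remain valid.
Cutting the line into $2\ell$ intervals instead of two, we obtain \eqref{coer} with the sums taken over all pairs.
The proof of Proposition \ref{prop4} now applies with $a_1,a_2\in\R^\ell$ and with $s$ in the closed unit ball of $\R^\ell$.
In Step 4, the exit map would be a retraction of this ball onto its boundary, which does not exist.
The resulting solution has mass $\ell M(\delta)$, and by \eqref{final} it tends to zero in $H^1(-\infty,L)$ for every $L$.
\end{proof}

\end{document}
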